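\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\iN}{\,\lrcorner\,}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ric}{\mathrm{Ric}}

\begin{document}

\title{A rigidity theorem for degenerate horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For any dimension, any cosmological constant and any compact connected gauge group, we consider a real analytic solution of the Einstein--Yang--Mills equations which contains a compact totally geodesic null hypersurface. Nothing is assumed about its generators or its surface gravity. We prove that this hypersurface is a Killing horizon, possibly after passing to an Abelian covering. No covering is needed in vacuum if $\Lambda\geq 0$, whereas one can be necessary if $\Lambda<0$. We deduce that a stationary, rotating, extremal analytic black hole is axisymmetric near its horizon, whatever its angular velocities. For these equations this removes the Diophantine condition from the rigidity theorem of Hollands and Ishibashi.
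\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\subsection{Motivations}
In 1972 S. Hawking \cite{hawking} showed that the event horizon of a stationary analytic black hole in four dimensions is a \emph{Killing horizon}: its null generators are orbits of a Killing field. A rotating black hole therefore has a second symmetry. In 1983 V. Moncrief and J. Isenberg \cite{mi83} found that stationarity can be traded for compactness: in an analytic electrovacuum space-time, a compact null hypersurface which is fibered by \emph{closed} generators is a Killing horizon. The two results are linked, because a stationary horizon has compact quotients (see \cite{frw}, and \cite{racz} for other matter fields).

In general the generators do not close. In dimension five or more this happens even for quotients of black holes, which may rotate in several planes with incommensurable angular velocities. For \emph{non degenerate} horizons, i.e.\ those with an incomplete generator, this difficulty has been overcome. Black holes were treated in \cite{hiw,mi08}. Compact Cauchy horizons in vacuum were treated in \cite{mi20} and then, without analyticity, by O. Petersen and I. R\'acz \cite{pr,petersen}, whose hypothesis on the surface gravity was established in \cite{rb,gm}.\\

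The \emph{degenerate} horizons, which include those of extremal black holes, have resisted. The transport equations along the generators lose their damping term and small divisors appear. S. Hollands and A. Ishibashi \cite{hi} proved rigidity for analytic extremal black holes, provided that the vector $\Omega$ of angular velocities is \emph{Diophantine}, i.e.\ that $|\Omega\cdot p|$ is bounded below by a negative power of $|p|$ for large integer vectors $p$. The other angular velocities were left open. For a general compact degenerate horizon, R. Hounnonkpe and E. Minguzzi \cite{hm} recently showed, using the theory of Riemannian flows, that the surface gravity can be normalized to zero. To our knowledge no Killing field had been obtained in this generality. The intrinsic rigidity theorem of M. Dunajski and J. Lucietti \cite{dl} starts from the near horizon equation, which in our situation is one of the things to be proved.\\

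We solve these problems with a mechanism which F. H\'elein \cite{helein} used to derive the Kaluza--Klein ansatz from field equations. It has two steps. First, structure equations with a horizontal right hand side force a manifold to fiber, with compact fibers. Second, the unwanted terms in the remaining equations are both constant and exact along these fibers, and so they vanish. In our case the fibers are the closures of the generators, lifted to a frame bundle, and the unwanted terms are the Taylor coefficients of the Killing equation. Computing a mean value involves no small divisor, so no arithmetic condition is needed.

\subsection{The main results}
Let $(\cM,g)$ be a time oriented Lorentzian manifold of dimension $n+2$, $n\geq 1$. Let $\mathfrak{G}$ be a compact connected Lie group with an invariant positive definite scalar product $\langle\cdot,\cdot\rangle$ on its Lie algebra. Let $A$ be a connection with curvature $F$ on a principal $\mathfrak{G}$-bundle $\cP\to\cM$. We assume that:
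\begin{enumerate}
\item[(i)] $(g,A)$ is a smooth solution of the Einstein--Yang--Mills system
\begin{equation}\label{eym}
\Ric_{ij}=\langle F_{il},F_j{}^l\rangle+\frac1n\Big(2\Lambda-\frac12\langle F_{lp},F^{lp}\rangle\Big)g_{ij},
\qquad \nabla^iF_{ij}=0.
\end{equation}
\end{enumerate}
The vacuum and Einstein--Maxwell equations are the cases $\mathfrak{G}=\{1\}$ and $\mathfrak{G}=U(1)$. A $\mathfrak{G}$-invariant vector field $\hat K$ on $\cP$, with projection $K$ on $\cM$, is called a \emph{symmetry} if $L_Kg=0$ and $L_{\hat K}A=0$. All hypersurfaces are smooth, embedded and without boundary. A \emph{generator field} of a null hypersurface is a future directed null vector field $V$ tangent to it. Its \emph{surface gravity} is the function $\kappa$ such that $\nabla_VV=\kappa V$.

\begin{theorem}\label{main}
Assume Hypothesis (i) and that:
\begin{enumerate}
\item[(ii)] $\cH\subset\cM$ is a compact, connected, totally geodesic null hypersurface.
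\end{enumerate}
Then there is a class $[\tau]\in H^1(\cH,\R)$ with the following properties. In (1) and (2), $\cH$ and a tubular neighbourhood of it are replaced by their smallest covering on which $[\tau]$ vanishes.
\begin{enumerate}
\item There is an invariant vector field $\hat K$ such that $K|_\cH$ is a generator field with constant surface gravity, and such that $L_Kg$ and $L_{\hat K}A$ vanish to infinite order along $\cH$.
\item If $(g,A)$ is real analytic, $\hat K$ can be chosen to be a symmetry over a neighbourhood of $\cH$.
\item The class $[\tau]$ is zero, so that no covering is needed, in each of the following cases:
\begin{enumerate}
\item[(a)] $\cH$ is non degenerate;
\item[(b)] some closed 1-form on $\cH$ is positive on generator fields;
\item[(c)] $\Ric(X,X)\geq0$ for all $X\in T\cH$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Condition (c) holds in vacuum if $\Lambda\geq0$. By (\ref{four}) below it also holds for any gauge group if $\dim\cM=4$ and $\Lambda\geq0$. Condition (b) leads to our second result.

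\begin{theorem}\label{bh}
Assume Hypothesis (i), with $(g,A)$ real analytic. Let $\cE\subset\cM$ be a connected totally geodesic null hypersurface and assume that:
\begin{enumerate}
\item[(iii)] there is a symmetry $\hat T$ whose projection $T$ is complete and tangent to $\cE$;
\item[(iv)] a compact hypersurface $\Sigma$ of $\cE$ meets each generator, and each orbit of $T$ in $\cE$, transversally and exactly once;
\item[(v)] the generators of $\cE$ are complete.
\end{enumerate}
Then there are Killing fields $K,\Phi_1,\cdots,\Phi_s$ on a neighbourhood of $\cE$, all of which lift to symmetries, such that:
\begin{enumerate}
\item along $\cE$, $K$ is nowhere zero and tangent to the generators;
\item the flow of each $\Phi_j$ has period $2\pi$, and $T,K,\Phi_1,\cdots,\Phi_s$ commute;
\item $T=K+\Omega_1\Phi_1+\cdots+\Omega_s\Phi_s$ for some constants $\Omega_j$.
\end{enumerate}
In particular $s\geq1$ unless $T$ is everywhere tangent to the generators.
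\end{theorem}

Hypotheses (iii)--(v) describe the horizon of a stationary extremal black hole. The conclusions are those of \cite{hi}, with no condition on $\Omega$. If the exterior region is simply connected, the Killing fields extend to it by Nomizu's theorem \cite{nomizu}, as usual.

\subsubsection{About the covering}
It cannot be avoided in general. Consider on $\{(v,r,x,y)\in\R^4;\ y>0\}$ the metric
\[
g=2\,dv\,dr-r^2dv^2+\frac{dx^2+dy^2}{y^2}.
\]
It is a product of two surfaces of curvature $-1$, hence a vacuum solution with $\Lambda=-1$. Set $\varepsilon=3+2\sqrt2$ and let $\Gamma$ be the group of isometries generated by
\[
(v,r,x,y)\longmapsto(v+p+q\sqrt2,\,r,\,x+p-q\sqrt2,\,y),\qquad p,q\in\mathbb{Z},
\]
and by $(v,r,x,y)\mapsto(\varepsilon v,r/\varepsilon,x/\varepsilon,y/\varepsilon)$. The last map normalizes the lattice of translations. So $\Gamma$ acts freely and properly, and $\cH=\{r=0\}/\Gamma$ is a torus bundle over the circle which satisfies (ii). Its generators form the non isometric Riemannian flow of Y. Carri\`ere \cite{carriere}.

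The algebra of local Killing fields of $g$ is $sl(2,\R)\oplus sl(2,\R)$. The elements fixed by the translations are the combinations of $\partial_v$ and $\partial_x$, and only $0$ is also fixed by the last map. Hence \emph{no connected neighbourhood of $\cH$ carries a non zero Killing field}.

\subsubsection{Remarks}
Solutions of (\ref{eym}) satisfy the null energy condition, so their compact Cauchy horizons are smooth and totally geodesic \cite{larsson,minguzzi}. Theorem \ref{main} applies to each component of such a horizon. Degenerate ones do occur for $\Lambda>0$: take $\{r=0\}$ in the product of $2\,dv\,dr+r^2dv^2$, $v\in\R/\mathbb{Z}$, with the unit 2-sphere.

For solutions which are only smooth we obtain the symmetry to infinite order and no more. Unique continuation from the horizon is not addressed here.

\subsection{Outline of the proof} ---
The soldering and connection forms on the bundle $\cY$ of orthonormal frames transverse to the generators obey structure equations with a horizontal right hand side. By theorems of Molino and Carri\`ere, $\cY$ is then fibered by tori, on which the generators wind densely. Mean values on these tori select a generator field $V$: its surface gravity is constant and, in the degenerate case, its mean speed does not vary from one torus to the next. The class $[\tau]$ is the obstruction to making this choice globally.

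We then extend $V$ to a symmetry order by order. The field equations say that the obstruction met at each order is invariant along the generators. This scheme is that of \cite{mi83,pr}. When the generators close, the obstruction is removed in \cite{mi83} by integrating on them.

\emph{Two cancellations} replace this integration. At the first order the obstruction is a non linear expression, but a weighted mean value on the tori shows that it vanishes. At higher orders it is the Lie derivative of a covariant derivative of the curvature. The difficulty is that we do not know that the flow of $V$ is conjugate to a linear one, so Lie transported frames may drift away by unbounded null rotations. Our choice of $V$ makes this drift sublinear. An algebraic property of unipotent groups then shows that it cannot make up for a non zero obstruction.

For a black hole, the rotations $\Phi_j$ still require the solution of an equation with small divisors. We obtain it last, from an elliptic equation.

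\section{Notations and geometry of the horizon}
Until Section \ref{secbh} we assume (i) and (ii).

\subsection{Intrinsic setting}
We set $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and we also write $\nabla$ for the covariant derivative of tensors with values in the adjoint bundle $\mathrm{ad}\,\cP$. Let $V$ be a generator field and $V^\flat=g(V,\cdot)$. A \emph{null frame} at a point of $\cH$ is a basis $(V,e_1,\cdots,e_n,L)$ in which the $e_a$ are orthonormal and tangent to $\cH$, and $L$ is null, orthogonal to the $e_a$, with $g(V,L)=1$. The vector $L$ is determined by the others. Consequently \emph{a linear isometry between null hyperplanes extends uniquely to an isometry of the ambient spaces}.

In this section $X,Y,Z$ are tangent to $\cH$. By (ii), $\nabla$ induces a torsion free connection $D$ on $\cH$, and
\[
D_XV=\omega(X)V,\qquad \kappa=\omega(V),
\]
for some 1-form $\omega$. In particular the flow of $V$ preserves $g|_{T\cH}$. Replacing $V$ by $fV$ replaces $\omega$ by $\omega+d\log f$ and $\kappa$ by $Vf+\kappa f$.

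We have $R(X,Y)V=d\omega(X,Y)V$. Since $g(R(V,X)Y,Z)=g(R(Y,Z)V,X)$ and $g(R(L,X)V,V)=0$, it follows that
\begin{equation}\label{curv}
R(V,X)Y\in\R V,\qquad \Ric(X,V)=d\omega(V,X).
\end{equation}
Thus $\Ric(V,V)=0$, which by (\ref{eym}) reads $\sum_a|F(V,e_a)|^2=0$. Hence $V\iN F=EV^\flat$ for a section $E$ of $\mathrm{ad}\,\cP$ over $\cH$. Then (\ref{eym}) gives $\Ric(X,V)=0$. Moreover $V\iN\nabla_XF=(\nabla_XE)V^\flat$, so the Yang--Mills equation evaluated on $V$ reduces to $\nabla_VE=0$. To summarize,
\begin{equation}\label{basic}
V\iN F=EV^\flat,\qquad\nabla_VE=0,\qquad V\iN d\omega=0.
\end{equation}
If $n=2$ we also deduce from (\ref{eym}) that
\begin{equation}\label{four}
\Ric(X,X)=\Big(\Lambda+\frac12|E|^2+\frac12|F(e_1,e_2)|^2\Big)g(X,X).
\end{equation}

The Lie derivative of $D$ is $(L_VD)(X,Y)=D^2_{X,Y}V+R(V,X)Y$. By (\ref{curv}) it is of the form $N(X,Y)V$, where the symmetric tensor $N$ is given by
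\[
N(X,Y)=(D_X\omega)(Y)+\omega(X)\omega(Y)+g(R(V,X)Y,L).
\]
Set $\Ric^Q(X,Y):=\sum_ag(R(e_a,X)Y,e_a)$. Computing $\Ric$ in a null frame gives
\begin{equation}\label{nh}
\Ric^Q(X,X)=\Ric(X,X)+2(D_X\omega)(X)+2\omega(X)^2-2N(X,X).
\end{equation}
For $\kappa=0$ and $N=0$ this is the near horizon equation. Lastly, the Lie derivative of $DV=\omega\otimes V$ gives $N(\cdot,V)=L_V\omega$. Hence, by (\ref{basic}),
\begin{equation}\label{NV}
\kappa\hbox{ is constant}\quad\Longrightarrow\quad L_V\omega=0\ \hbox{ and }\ N(\cdot,V)=0.
\end{equation}

\subsection{Introducing transverse frames}
The quotient $Q=T\cH/\R V$ is a Euclidean bundle of rank $n$, on which $D$ induces a metric connection. Let $\cY$ be a connected component of its orthonormal frame bundle. It is a compact principal bundle over $\cH$ with group $O(n)$ or $SO(n)$. We identify covariant tensors on $\cH$ with their pull-backs to $\cY$. The soldering forms $\theta^a$ and the connection forms $\varphi^a{}_b$ satisfy
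\begin{equation}\label{structure}
\left\{\begin{array}{ccl}
d\theta^a+\varphi^a{}_b\wedge\theta^b&=&0\\
d\varphi^a{}_b+\varphi^a{}_c\wedge\varphi^c{}_b&=&\frac12R^a{}_{bcd}\,\theta^c\wedge\theta^d,
\end{array}\right.
\end{equation}
where the form of the last term comes from (\ref{curv}).

We still denote by $V$ the horizontal lift of $V$ to $\cY$. It spans the common kernel of $\theta$ and $\varphi$ and, by (\ref{structure}), it preserves these forms. So they descend locally to the soldering and Levi-Civita forms of a Riemannian metric on the space of generators, whose Ricci tensor is $\Ric^Q$. The flow $e^{tV}$ on $\cY$ is the parallel transport of frames of $Q$. It is also their Lie transport, because $D_XV\in\R V$.

\subsection{Useful relations}
Choose a 1-form $\alpha$ on $\cH$ with $\alpha(V)=1$ and set $\beta:=L_V\alpha$, so that $\beta(V)=0$. Define vector fields $X_a$ on $\cY$ by
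\[
\theta^b(X_a)=\delta^b_a,\qquad\varphi(X_a)=0,\qquad\alpha(X_a)=0.
\]
Indices $a,b$ on a tensor denote its values on these fields. Let $Y_1,Y_2,\ldots$ be the fundamental vector fields of an orthonormal basis of $so(n)$. Since $V$ preserves $\theta$ and $\varphi$,
\begin{equation}\label{brackets}
[V,X_a]=-\beta_aV,\qquad[V,Y_j]=0.
\end{equation}

Let $\sigma(X,Y):=(D_X\alpha)(Y)$. Then $L_V\sigma=D\beta-N$, and $(D\beta)_{ab}=X_a\beta_b$ because $\beta$ is a section of $Q^*$. We also have $\sigma(\cdot,V)=-\omega$ and $\sigma(V,\cdot)=\beta-\omega$. So (\ref{brackets}) gives $(L_V\sigma)_{ab}=V\sigma_{ab}+\beta_a(\beta_b-\omega_b)-\omega_a\beta_b$, and therefore
\begin{equation}\label{Nab}
N_{ab}=(X_a\beta_b-\beta_a\beta_b)+\beta_a\omega_b+\omega_a\beta_b-V\sigma_{ab}.
\end{equation}

\section{The fibration}
In \cite{helein} the leaves themselves are compact. Here we must use their closures. We rely on the following statement, which combines Molino's structure theorem for transversally parallelizable foliations \cite[Chapter 4]{molino} with Carri\`ere's theorem on Riemannian flows with dense orbits \cite{carriere}.

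\begin{theorem}[Molino, Carri\`ere]\label{mc}
On a compact connected manifold $\cY$ of dimension $q+1$, let $\eta^1,\cdots,\eta^q$ be pointwise independent 1-forms whose common kernel is an oriented line field. Assume that each $d\eta^i$ is a combination, with functions as coefficients, of the $\eta^j\wedge\eta^l$. Then the closures of the integral curves of the line field are the fibers of a smooth fibration $\cY\to\cX$. Each point of $\cX$ lies in an open ball $\cU$ over which there is a smooth trivialization $\T^m\times\cU$, in which the oriented line field is spanned by a constant vector field $\nu\in\R^m$ with rationally independent coordinates.
\end{theorem}

By (\ref{structure}) this applies to $(\theta,\varphi)$. We call these trivializations \emph{charts}. In a chart we denote by $\overline S$ the average of a function or tensor field $S$ under $\T^m$. The orbits of $\nu$ are dense in the fibers, so any tensor field preserved by $\nu$ is $\T^m$-invariant. This is the case for $\theta$, $\varphi$ and, by (\ref{basic}), for $d\omega$.

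Theorem \ref{mc} says nothing about parametrizations. A generator field reads
\[
V=\nu/\rho
\]
in a chart, where $\rho$ is a positive function. Weyl's equidistribution theorem gives the time mean of a smooth function $f$:
\begin{equation}\label{mean}
\mathsf{m}_V(f):=\lim_{t\to+\infty}\frac1t\int_0^tf\circ e^{sV}ds=\overline{\rho f}\,/\,\overline\rho .
\end{equation}

\begin{lemma}\label{exact}
In any chart and for any smooth function $f$,
\[
\overline{\rho\,Vf}=0,\qquad\overline{\rho\,(X_af-\beta_af)}=X_a\big(\overline{\rho f}\big),\qquad Y_j\overline\rho=0 .
\]
\end{lemma}
\noindent\emph{Proof} --- The first relation is clear, since $\rho Vf=\nu f$. Let $Z$ be one of the fields $X_a$ or $Y_j$, and write $[V,Z]=-\gamma V$ according to (\ref{brackets}). The functions $\theta(Z)$ and $\varphi(Z)$ are constant and the forms $\theta,\varphi$ are invariant. Hence $Z=\overline Z+cV$ for some function $c$. From $[\nu,\overline Z]=0$ we get $\gamma=-(\overline Z\rho)/\rho-Vc$, and so
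\[
\rho\,(Zf-\gamma f)=\overline Z(\rho f)+\nu(cf).
\]
The average of the right hand side is $\overline Z(\overline{\rho f})=Z(\overline{\rho f})$. For $Z=X_a$ this is the second relation. For $Z=Y_j$ and $f=1$ it is the third one.\hfill$\square$

\section{Normalization of the generator field}\label{secnorm}
\subsection{The surface gravity}
We first make $\kappa$ constant. This is known to be possible \cite{rb,gm,hm}, but the charts give a short proof.

Start from any generator field $V_0$, with associated $\omega_0$, $\kappa_0$ and $\rho_0$. In a chart the form $\omega_0-\overline{\omega_0}$ is closed, because $d\omega_0$ is invariant. It is cohomologous to its average, which is zero. Hence $\omega_0=\overline{\omega_0}+d\psi_0$ for some function $\psi_0$. The function $c:=\overline{\omega_0}(\nu)$ is constant, since $dc=-\nu\iN d\omega_0=0$. By (\ref{mean}) it has the same sign as $\mathsf{m}_{V_0}(\kappa_0)$. As $\cY$ is connected, this sign $\kappa\in\{-1,0,1\}$ is the same in all charts.

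We look for a positive solution $f$ of
\begin{equation}\label{sg}
V_0f+\kappa_0f=\kappa .
\end{equation}
In a chart this reads $(\nu+c)(e^{\psi_0}f)=\kappa\rho_0e^{\psi_0}$. If $\kappa=0$ we take $f=e^{-\psi_0}$. Otherwise we take
\[
f=e^{-\psi_0}\int_0^\infty e^{-|c|s}\,(\rho_0e^{\psi_0})\circ e^{-\kappa s\nu}\,ds .
\]
We glue these solutions by a partition of unity on $\cX$ and average the result over the structure group of $\cY$. Both operations preserve (\ref{sg}). This gives a generator field $V_1=fV_0$ on $\cH$ with constant surface gravity $\kappa$.

The flow of $V_1$ is complete, so $\cH$ is degenerate if and only if $\kappa=0$. If $\kappa\neq0$ we set $V:=V_1$ and $\tau:=0$, which accounts for case (a) of Theorem \ref{main}.

\subsection{The mean speed}
Assume that $\kappa=0$. Then $V_1$ can still be multiplied by any positive function which is constant along the generators. Let $\omega_1,\alpha_1,\beta^1,\rho_1$ be associated with $V_1$, and set $\tau_a:=-\mathsf{m}_{V_1}(\beta^1_a)$. Time means commute with the structure group, so $\tau:=\tau_a\theta^a$ is a 1-form on $\cH$. By (\ref{mean}) and Lemma \ref{exact}, $\tau_a=X_a\log\overline{\rho_1}$. Since $V_1\overline{\rho_1}=Y_j\overline{\rho_1}=0$, we get
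\begin{equation}\label{tau}
\tau=d\log\overline{\rho_1}\qquad\hbox{in every chart.}
\end{equation}
So $\tau$ is smooth and closed, and $\tau(V_1)=0$. If $V_1f=0$, replacing $V_1$ by $e^fV_1$ replaces $\tau$ by $\tau-df$ and $\omega_1$ by $\omega_1+df$. Thus the class $[\tau]$ and the form $\omega_1+\tau$ do not depend on the choice of $V_1$.

We now pass to the covering of Theorem \ref{main}, keeping the same notations. There $\tau=d\psi$, and we set
\[
V:=e^\psi V_1,\qquad\hbox{so that }\ \omega=\omega_1+\tau\ \hbox{ and }\ \kappa=0.
\]
By (\ref{tau}) the charts lift to the covering. Hence $\cY$ is still a union of charts, $V$ is complete and its orbits are relatively compact. Moreover
\begin{equation}\label{normal}
\overline\rho=e^{-\psi}\,\overline{\rho_1}\quad\hbox{is constant in every chart.}
\end{equation}
For any $\alpha$ with $\alpha(V)=1$, Lemma \ref{exact} with $f=1$, and then with $f=\beta_b$, now gives
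\begin{equation}\label{zero}
\overline{\rho\,\beta_a}=0,\qquad\overline{\rho\,(X_a\beta_b-\beta_a\beta_b)}=0 .
\end{equation}

\section{The two cancellations}
Let $V$ be the field chosen in Section \ref{secnorm}. The differential of its flow preserves $g|_{T\cH}$, so it extends uniquely to a flow $\Psi_t$ of isometries of $T\cM|_\cH$. We let $\Psi_t$ act on $\mathrm{ad}\,\cP$ by parallel transport along the generators. For a space-time tensor $S$ defined along $\cH$, possibly with values in $\mathrm{ad}\,\cP$, we set
\[
\delta S:=\frac{d}{dt}\Big|_{t=0}\Psi_t^*S .
\]
Then $\delta$ is a derivation and $\delta g=0$, $\delta V=0$.

\subsection{The connection of the horizon}
\begin{lemma}\label{first}
If $\kappa=0$ and $L_VN=0$, then $N=0$.
\end{lemma}
\noindent\emph{Proof} --- By (\ref{NV}), $\omega$ and $N$ vanish on $V$. Both are preserved by $V$. So by (\ref{brackets}) the functions $\omega_a$ and $N_{ab}$ are constant along $V$, hence on the fibers. Multiply (\ref{Nab}) by $\rho$ and take the average. The left hand side gives $\overline\rho\,N_{ab}$. The right hand side gives zero, by (\ref{zero}) and Lemma \ref{exact}.\hfill$\square$

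\subsection{Tensors}
We need an elementary form of the fact that orbits of unipotent groups are closed \cite{rosenlicht}. We say that a continuous linear action $(z,S)\mapsto z\cdot S$ of the additive group of a real vector space $\mathsf{Z}$ on a real vector space $\mathsf{E}$, both finite dimensional, is \emph{unipotent} if it is triangular with unit diagonal in some basis. This property passes to subspaces of $\mathsf{Z}$ and to quotients of $\mathsf{E}$.

\begin{lemma}\label{unip}
For a unipotent action, the stabilizer of any $S\in\mathsf{E}$ is a linear subspace of $\mathsf{Z}$. If a family $z(t)$ is such that $z(t)\cdot S$ is bounded, then $z(t)$ stays at a bounded distance from this subspace.
\end{lemma}
\noindent\emph{Proof} --- We argue by induction on $\dim\mathsf{E}$, the case $\mathsf{E}=0$ being trivial. Let $e\neq0$ be a fixed vector. By the induction hypothesis the stabilizer $\mathsf{Z}'$ of the class of $S$ in $\mathsf{E}/\R e$ is a subspace, and $z(t)=z'(t)+O(1)$ with $z'(t)\in\mathsf{Z}'$. Then $z'(t)\cdot S$ is bounded. For $z\in\mathsf{Z}'$ we have $z\cdot S=S+\ell(z)e$, where $\ell$ is continuous and additive, hence linear. So $\ell(z'(t))$ is bounded, and $z'(t)$ stays at a bounded distance from $\ker\ell$, which is the stabilizer of $S$.\hfill$\square$

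\begin{lemma}\label{second}
If $\kappa=0$ and $\delta(\delta S)=0$, then $\delta S=0$.
\end{lemma}
\noindent\emph{Proof} --- Fix $\mathsf{y}\in\cY$. Let $\mathbf{e}(t)=(V,e_a(t),L(t))$ be the null frame with $e_a(t)\in\ker\alpha$ which projects to the frame $e^{tV}(\mathsf{y})$ of $Q$. Then $\Psi_t\mathbf{e}(0)$ is obtained from $\mathbf{e}(t)$ by the null rotation
\[
V\mapsto V,\qquad e_a\mapsto e_a+z_aV,\qquad L\mapsto L-\sum_az_ae_a-\frac12|z|^2V,
\]
with parameter $z_a(t)=\alpha(\Psi_te_a(0))$. Null rotations define a unipotent action of $\R^n$ on the components of tensors. We have $z(0)=0$ and $dz_a/dt=\beta_a(e^{tV}(\mathsf{y}))$. So (\ref{mean}) and (\ref{zero}) give
\begin{equation}\label{sublinear}
z(t)=o(t)\qquad\hbox{as }t\to+\infty .
\end{equation}

We trivialize $\mathrm{ad}\,\cP$ along the orbit by a parallel orthonormal frame. Let $S_0$ and $S_1$ be the components of $S$ and $\delta S$ in $\mathbf{e}(0)$. By hypothesis their components in $\Psi_t\mathbf{e}(0)$ are $S_0+tS_1$ and $S_1$. Their components in $\mathbf{e}(t)$ are bounded, because the orbit is relatively compact in $\cY$. Thus
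\[
z(t)\cdot S_1=O(1),\qquad z(t)\cdot(S_0+tS_1)=O(1).
\]
These two relations and (\ref{sublinear}) are preserved if we add a bounded term to $z(t)$.

By Lemma \ref{unip} we may therefore assume that $z(t)$ lies in the stabilizer $\mathsf{Z}'$ of $S_1$. Suppose that $S_1\neq0$. Then $z(t)\cdot S_0$ is bounded modulo $\R S_1$. Applying Lemma \ref{unip} to the action of $\mathsf{Z}'$ on the quotient by $\R S_1$, we may further assume that $z(t)$ lies in a subspace of $\mathsf{Z}'$ on which $z\cdot S_0=S_0+\ell(z)S_1$. As before $\ell$ is linear. The second relation becomes $\ell(z(t))+t=O(1)$, which contradicts (\ref{sublinear}).\hfill$\square$

\section{The Killing equation to all orders}\label{secformal}
In this section $\kappa$ is any constant. Let $r$ be a defining function of $\cH$ such that $dr=V^\flat$ along $\cH$. On $\cH$ the gradient of $|\nabla r|^2$ is $2\nabla_VV=2\kappa V$, and a null frame gives $\Box r=2\kappa$, where $\Box=\nabla^i\nabla_i$. Hence $|\nabla r|^2=2\kappa r+O(r^2)$ and, for any smooth tensor $S$ and any $k\geq1$,
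\begin{equation}\label{box}
\Box(r^kS)=2k\,r^{k-1}\big(\nabla_{\nabla r}S+k\kappa S\big)+O(r^k).
\end{equation}
We denote by $S^\top$ the restriction of a covariant tensor $S$ to $T\cH$.

An invariant vector field $\hat K$ is the sum of the horizontal lift of $K$ and of a vertical field, given by a section $\chi$ of $\mathrm{ad}\,\cP$. We set
\[
h:=L_Kg,\qquad\dot A:=L_{\hat K}A=K\iN F+\nabla\chi .
\]
We say that $\hat K$ is \emph{of order $k$} if $K=V$ and $\chi=0$ on $\cH$, and if
\[
h=r^kw,\qquad\dot A=r^ku
\]
with $w$ and $u$ smooth.

\subsection{Corrections}\label{corr}
Let $\hat K$ be of order $k\geq0$. Add $r^{k+1}Z$ to $K$ and $r^{k+1}\eta$ to $\chi$. Along $\cH$ this adds
\[
(k+1)(V^\flat\otimes Z^\flat+Z^\flat\otimes V^\flat)\ \hbox{ to }w,\qquad(k+1)\,\eta\,V^\flat\ \hbox{ to }u .
\]
So if $w^\top=0$ we can achieve $h=O(r^{k+1})$ without changing $u$ on $\cH$. If also $u^\top=0$ we can reach order $k+1$.

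For $k=0$ we have $w^\top=L_V(g|_{T\cH})=0$ and $u^\top=(V\iN F)^\top=0$. Hence a field of order $1$ exists. From now on $\hat K$ is of order $k\geq1$, and we prove that $w^\top=0$ and $u^\top=0$. Since $h=0$ and $\chi=0$ on $\cH$, the operator $L_{\hat K}$ restricts to $\delta$ along $\cH$.

\subsection{The linearized equations}
Set $\zeta_j:=\nabla^ih_{ij}-\frac12\nabla_j\mathrm{tr}\,h$ and $\dot F_{ij}:=(L_{\hat K}F)_{ij}=\nabla_i\dot A_j-\nabla_j\dot A_i$. Then
\begin{equation}\label{lead}
\begin{array}{rcl}
\zeta&=&k\,r^{k-1}\big(w(\nabla r,\cdot)-\frac12(\mathrm{tr}\,w)\,dr\big)+O(r^k),\\
\nabla^i\dot A_i&=&k\,r^{k-1}u(\nabla r)+O(r^k),\\
\dot F&=&k\,r^{k-1}dr\wedge u+O(r^k).
\end{array}
\end{equation}
We apply $L_{\hat K}$ to (\ref{eym}). Terms which are algebraic in $h$ and $\dot A$ are $O(r^k)$, so the usual variation formulas give
\begin{equation}\label{linE}
\begin{split}
-\Box h_{ij}+\nabla_i\zeta_j+\nabla_j\zeta_i
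={}&2\langle\dot F_{il},F_j{}^l\rangle+2\langle\dot F_{jl},F_i{}^l\rangle\\
&-\frac2n\langle\dot F_{lp},F^{lp}\rangle g_{ij}+O(r^k),
\end{split}
\end{equation}
\begin{equation}\label{linYM}
\Box\dot A_j-\nabla_j\nabla^i\dot A_i=(\hbox{terms linear in }\nabla h)+O(r^k).
\end{equation}

\begin{lemma}\label{constraints}
On $\cH$ we have $u(V)=0$ and $w^\top(V,\cdot)=0$. Moreover $\nabla\zeta=r^{k-1}S$, where $S$ is smooth and $S^\top=0$.
\end{lemma}
\noindent\emph{Proof} --- Assume first that $k\geq2$. By (\ref{box}), (\ref{linE}) and (\ref{linYM}), both $\nabla_i\zeta_j+\nabla_j\zeta_i$ and $\nabla_j\nabla^i\dot A_i$ are $O(r^{k-1})$. The symmetric product by $V^\flat$ is injective on 1-forms. So the coefficients of $r^{k-1}$ in the first two lines of (\ref{lead}) vanish on $\cH$, which gives the first two claims. It also gives $\zeta=r^k\zeta'$ with $\zeta'$ smooth. Then $S=kV^\flat\otimes\zeta'$ on $\cH$, and $S^\top=0$.

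Assume now that $k=1$. For $X,Y\in T\cH$ we have $(L_K\nabla)(X,Y)=N(X,Y)V$. On the other hand
\[
2g\big((L_K\nabla)(X,Y),L\big)=(\nabla_Xh)(Y,L)+(\nabla_Yh)(X,L)-(\nabla_Lh)(X,Y),
\]
and $\nabla h=V^\flat\otimes w$ on $\cH$. Therefore
\begin{equation}\label{wN}
w^\top=-2N\qquad\hbox{if }k=1 .
\end{equation}
By (\ref{NV}), $w^\top(V,\cdot)=0$. Then $\zeta^\top=0$ by (\ref{lead}), and $(\nabla\zeta)^\top=D(\zeta^\top)=0$. Lastly (\ref{lead}) and (\ref{basic}) give $-u(V)V^\flat=V\iN\dot F=\delta(EV^\flat)=0$.\hfill$\square$

\subsection{The metric}
We divide (\ref{linE}) by $r^{k-1}$ and evaluate it on $X,Y\in T\cH$. By (\ref{lead}) and (\ref{basic}) the right hand side is a combination of
\[
\langle u(X),F(Y,V)\rangle,\qquad\langle u(Y),F(X,V)\rangle,\qquad\langle u(V),E\rangle\,g(X,Y),
\]
which all vanish. By (\ref{box}) and Lemma \ref{constraints} we are left with $(\nabla_Vw+k\kappa w)^\top=0$. Since $w^\top$ is a tensor on $Q$, this is the same as
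\begin{equation}\label{transport}
L_Vw^\top+k\kappa\,w^\top=0 .
\end{equation}

If $\kappa\neq0$, then $\cH$ is compact and $V|w^\top|^2=-2k\kappa|w^\top|^2$. At a maximum of $|w^\top|^2$ this shows that $w^\top=0$, as in \cite{pr}.

If $\kappa=0$ and $k=1$, then $w^\top=0$ by (\ref{wN}), (\ref{transport}) and Lemma \ref{first}.

If $\kappa=0$ and $k\geq2$, we use the curvature. For a symmetric tensor $w$ along $\cH$ set
\[
[w]_{ijlp}:=V_iV_lw_{jp}+V_jV_pw_{il}-V_iV_pw_{jl}-V_jV_lw_{ip}.
\]
We have $[w](L,X,L,Y)=w(X,Y)$ for $X,Y\in T\cH$, and $[w]=0$ if $w$ is a symmetric product by $V^\flat$. So $[w]=0$ if and only if $w^\top=0$.

The variation of the covariant Riemann tensor is
\[
(L_KR)_{ijlp}=\pm\frac12\big(\nabla_i\nabla_lh_{jp}+\nabla_j\nabla_ph_{il}-\nabla_i\nabla_ph_{jl}-\nabla_j\nabla_lh_{ip}\big)+O(r^k),
\]
the sign depending only on the ordering of the indices. On $\cH$ we have $\nabla^kh=k!\,(V^\flat)^{\otimes k}\otimes w$. Since $L_K\nabla=O(r^{k-1})$, the commutator of $L_K$ and $\nabla^{k-2}$ vanishes on $\cH$. Hence
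\[
\delta(\nabla^{k-2}R)=\pm\frac{k!}{2}\,(V^\flat)^{\otimes(k-2)}\otimes[w].
\]
Now $\delta[w]=[\delta w]$, and $(\delta w)^\top=L_Vw^\top=0$ by (\ref{transport}). So $\delta$ annihilates the right hand side. Lemma \ref{second}, applied to $S=\nabla^{k-2}R$, shows that $[w]=0$. Thus $w^\top=0$ in all cases.

\subsection{The gauge field}
By \S\ref{corr} we may now assume that $h=O(r^{k+1})$. The right hand side of (\ref{linYM}) is then $O(r^k)$. So is $\nabla^i\dot A_i$, because $u(V)=0$. Dividing (\ref{linYM}) by $r^{k-1}$ and restricting it to $T\cH$, we get
\[
(\nabla_Vu+k\kappa u)^\top=0 .
\]
If $\kappa\neq0$ the maximum of $|u^\top|^2$ is zero, as before. If $\kappa=0$ this equation and $u(V)=0$ give $(\delta u)^\top=0$, i.e.\ $\delta(V^\flat\wedge u)=0$. Since $L_K\nabla$ and $\dot A$ are $O(r^k)$, the last line of (\ref{lead}) gives
\[
\delta(\nabla^{k-1}F)=k!\,(V^\flat)^{\otimes(k-1)}\otimes(V^\flat\wedge u).
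\]
Lemma \ref{second}, applied to $S=\nabla^{k-1}F$, shows that $V^\flat\wedge u=0$, i.e.\ $u^\top=0$.

We have shown that a field of order $k$ can be turned into a field of order $k+1$ by a correction which is $O(r^{k+1})$. Borel's lemma then gives assertion (1) of Theorem \ref{main}.

\section{The symmetry}
\subsection{Analytic solutions}
The next lemma is a variant of classical results of Cartan and Nomizu \cite{nomizu}.

\begin{lemma}\label{extension}
Let $\cN$ be a null hypersurface in an analytic Lorentzian manifold $(\cP,\hat g)$ with curvature $\hat R$. Let $\xi$ be a vector field on $\cN$ whose flow preserves $\hat g|_{T\cN}$, and let $\Psi_t$ be the isometric extension to $T\cP|_\cN$ of the differential of this flow. Assume that $\Psi_t$ preserves the connection of $T\cP|_\cN$ and all the tensors $\nabla^k\hat R|_\cN$. Then $\xi$ extends to a Killing field on a neighbourhood of $\cN$. The germ of this extension is unique.
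\end{lemma}
\noindent\emph{Proof} --- The Lie derivative associated with $\Psi_t$ is $\nabla_\xi-B$, where $B$ is a skew symmetric endomorphism of $T\cP|_\cN$. Since $\Psi_t$ extends the differential of the flow and preserves the connection,
\begin{equation}\label{kt}
\nabla_X\xi=BX,\qquad\nabla_XB=\hat R(X,\xi),\qquad\forall X\in T\cN .
\end{equation}
Any Killing field, together with its covariant derivative, solves this linear system in all directions.

Fix $\mathsf{x}\in\cN$ and let $f_t:=\exp_{e^{t\xi}(\mathsf{x})}\circ\,\Psi_t\circ\exp_\mathsf{x}^{-1}$. For small $t$ it is defined and analytic on a fixed connected neighbourhood of $\mathsf{x}$. The Taylor coefficients of a metric in normal coordinates are universal polynomials in the $\nabla^k\hat R$. So $f_t^*\hat g-\hat g$ vanishes to infinite order at $\mathsf{x}$, and $f_t$ is an isometry. Thus $\xi^\mathsf{x}:=\partial_tf_t|_{t=0}$ is a Killing field, and $(\xi^\mathsf{x},\nabla\xi^\mathsf{x})=(\xi,B)$ at $\mathsf{x}$. By (\ref{kt}) this equality holds on $\cN$ near $\mathsf{x}$.

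Now extend $(\xi,B)$ by solving (\ref{kt}) along the fibers of a tubular neighbourhood. Near each $\mathsf{x}\in\cN$ the result is $\xi^\mathsf{x}$, so it is a Killing field near $\cN$. For uniqueness, if a Killing field vanishes on $\cN$, its covariant derivative is skew symmetric and vanishes on a hyperplane. So it is zero on $\cN$, and the field is zero nearby.\hfill$\square$\\

Assume that $(g,A)$ is analytic. We apply the lemma to the Kaluza--Klein metric $\hat g=g+\langle A,A\rangle$ on the bundle $\cP$, to $\cN=\cP|_\cH$, and to the horizontal lift $\xi$ of $V$. For the field $\hat K$ of Section \ref{secformal}, $L_{\hat K}\hat g$ vanishes to infinite order along $\cN$, so the hypotheses hold. If we use a $\mathfrak{G}$-invariant tubular neighbourhood, the extension is $\mathfrak{G}$-invariant. An invariant Killing field of $\hat g$ preserves the fundamental vector fields, hence $A$, hence $g$. This proves assertion (2) of Theorem \ref{main}.

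\subsection{Vanishing of the class $[\tau]$}\label{sectau}
It remains to treat cases (b) and (c) when $\kappa=0$. We return to the compact manifold $\cH$.

\emph{Case} (b). Let $\eta$ be a closed 1-form with $\eta(V_1)>0$. In a chart $\overline\eta$ is closed and invariant, so $\overline\eta(\nu)$ is a positive constant. By (\ref{mean}) the function $q:=\mathsf{m}_{V_1}(\eta(V_1))$, which is defined on $\cH$, is equal to $\overline\eta(\nu)/\overline{\rho_1}$. Hence $\tau=-d\log q$ by (\ref{tau}). We can take $V=V_1/q$. It is the only generator field such that
\begin{equation}\label{unit}
\kappa=0\qquad\hbox{and}\qquad\mathsf{m}_V(\eta(V))=1 .
\end{equation}

\emph{Case} (c). We use the following consequence of the strong maximum principle and of the Fredholm alternative.
\begin{itemize}
\item[($*$)] Let $\mathscr{D}$ be a real scalar elliptic operator of order two, without term of order zero, on a compact connected manifold. Then any smooth function is the sum of a constant and of some $\mathscr{D}f$, where $f$ is unique up to a constant.
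\end{itemize}
The forms $\tau$ and $\omega=\omega_1+\tau$ are defined on $\cH$ and descend to the local spaces of generators. We use the Riemannian calculus of these spaces. For $f$ constant along the generators we set
\[
\Delta_\omega f:=\Delta f+2\langle\omega,df\rangle .
\]
By (\ref{brackets}) the fields $X_a$ and $Y_j$ project to $\cX$, and they span its tangent spaces. So $\mathscr{D}:=\sum_a(X_a^2+2\omega_aX_a)+\sum_jY_j^2$ is an elliptic operator on $\cX$. It commutes with the structure group of $\cY$. The invariant functions on $\cX$ are the functions on $\cH$ which are constant along the generators, and on them $\mathscr{D}=\Delta_\omega$.

Using ($*$) and averaging over the structure group, we can replace $V_1$ by $e^fV_1$, i.e.\ $\tau$ by $\tau-df$, so that
\[
\mathrm{div}\,\tau+2\langle\omega,\tau\rangle\quad\hbox{is constant.}
\]
We showed in Section \ref{secformal} that $N=0$. As in \cite{kww}, we read (\ref{nh}) as a lower bound on a Bakry--\'Emery tensor. Bochner's formula for the closed form $\tau$ gives
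\[
\begin{array}{ccl}
\frac12\Delta_\omega|\tau|^2&=&|D\tau|^2+\Ric^Q(\tau^\sharp,\tau^\sharp)-2(D_{\tau^\sharp}\omega)(\tau^\sharp)\\[2pt]
&=&|D\tau|^2+\Ric(\tau^\sharp,\tau^\sharp)+2\langle\omega,\tau\rangle^2,
\end{array}
\]
where $\tau^\sharp\in\ker\alpha_1$ is dual to $\tau$. All the terms of the last line are non negative. By the maximum principle on $\cX$, $|\tau|^2$ is constant, and so $D\tau=0$.

The density $\mu=|\alpha_1\wedge\theta^1\wedge\cdots\wedge\theta^n|$ on $\cH$ is preserved by $V_1$. The divergence of $\tau^\sharp$ with respect to $\mu$ is
\[
\mathrm{div}\,\tau+d\alpha_1(\tau^\sharp,V_1)=-\beta^1(\tau^\sharp).
\]
Its integral vanishes, and so does the integral of its time mean. The $\tau_a$ are constant along $V_1$, so by their definition this time mean is $|\tau|^2$. Hence $\tau=0$, and Theorem \ref{main} is proved.

\section{Extremal black holes}\label{secbh}
We now prove Theorem \ref{bh}. Let $v$ be the function on $\cE$ such that $Tv=1$ and $v|_\Sigma=0$. Its level sets are transverse to the generators. Changing $T$ into $-T$ if necessary, we assume that $dv$ is positive on generator fields.

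\subsection{The horizon Killing field}
Choose a $T$-invariant vector field $L$ along $\cE$, transverse to $\cE$. As $\Sigma$ is compact, the map $(\mathsf{x},r)\mapsto\exp_\mathsf{x}(rL)$ is an equivariant local diffeomorphism on $\cE\times(-\epsilon,\epsilon)$ for some $\epsilon>0$. We pull back $(g,A)$ by this map and take the quotient by the time one flow of $\hat T$. We get a solution of (\ref{eym}) which contains the compact degenerate horizon $\cH=\cE/\mathbb{Z}$. It satisfies (b) with $\eta=dv$.

Let $V$ be the field characterized by (\ref{unit}), lifted to $\cE$. It is complete, and it commutes with $T$ by uniqueness. Section \ref{secformal} shows that $L_VD=0$ and provides a symmetry to infinite order along $\cE$. By Lemma \ref{extension} the horizontal lift of $V$ extends to a symmetry $\hat K$ over a neighbourhood of $\cE$. The Killing field $[\hat T,\hat K]$ vanishes over $\cE$, hence near it.

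\subsection{An invariant cross section}
The flow of $V$ identifies $\cE$ with $\R\times\Sigma$. Let $v_0$ be the first coordinate. We look for a function $v_1=v_0+f$, with $f\in\mathscr{C}^\infty(\Sigma)$, such that $Tv_1=1$. The field $T$ projects to a Killing field of $\Sigma$, so this is a cohomological equation for $f$ along a linear flow on tori. It is for equations of this kind that \cite{hi} uses the Diophantine condition.

We solve it by imposing an elliptic gauge condition, of a type used for isolated and extremal horizons in \cite{abl,ll}. For any function $v_1$ with $Vv_1=1$ consider the symmetric tensor
\[
C(v_1):=Ddv_1+\omega\otimes dv_1+dv_1\otimes\omega .
\]
It vanishes on $V$, because $(Ddv_1)(\cdot,V)=-\omega$ and $\omega(V)=0$. It is preserved by $V$, because $D$, $\omega$ and $dv_1$ are. So it is a tensor on $\Sigma$, and
\[
\mathrm{tr}\,C(v_0+f)=\mathrm{tr}\,C(v_0)+\Delta_\omega f .
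\]
By ($*$) there is a function $v_1$ such that $Vv_1=1$ and $\mathrm{tr}\,C(v_1)$ is constant, and it is unique up to a constant.

The flow of $T$ preserves these two conditions. Hence $Tv_1$ is a constant $c$. The function $v_1-cv$ is $T$-invariant, hence bounded. Along an orbit of $V$ we have $v_1=t+O(1)$ and, by (\ref{unit}), $v=t+o(t)$. Therefore $c=1$.

\subsection{The rotations}
It follows that $\hat T-\hat K$ is tangent to the compact Riemannian manifold $\hat\Sigma:=\cP|_{\{v_1=0\}}$. It is a $\mathfrak{G}$-invariant Killing field there. The closure of its flow in the isometry group of $\hat\Sigma$ is a torus $\hat{\mathsf{T}}$ which commutes with $\mathfrak{G}$.

The flow of $\hat K$ identifies $\cN=\cP|_\cE$ with $\R\times\hat\Sigma$, and we let $\hat{\mathsf{T}}$ act on the second factor. Since $[\hat T,\hat K]=0$, the flow of $\hat T-\hat K$ on $\cN$ is a dense subgroup of $\hat{\mathsf{T}}$. This subgroup preserves $\hat g|_{T\cN}$. Its isometric extension preserves the connection of $T\cP|_\cN$ and all the $\nabla^k\hat R|_\cN$. By continuity the whole torus has these properties. Lemma \ref{extension} then extends every element of its Lie algebra to a symmetry near $\cN$. By uniqueness these symmetries commute with each other and with $\hat K$, and $\hat T-\hat K$ is one of them.

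The torus $\hat{\mathsf{T}}$ projects onto a torus of isometries of $\{v_1=0\}$, of some dimension $s$. Choose a basis of its Lie algebra made of fields with period $2\pi$, and let $\Phi_1,\cdots,\Phi_s$ be the corresponding Killing fields of $g$. The time $2\pi$ flow of $\Phi_j$ is defined near $\cE$, and it is an isometry which fixes the null hypersurface $\cE$ pointwise. So its differential along $\cE$ is the identity, and it is the identity near $\cE$. Finally $T-K$ belongs to this Lie algebra, i.e.
\[
T=K+\Omega_1\Phi_1+\cdots+\Omega_s\Phi_s .
\]
This proves Theorem \ref{bh}.

\end{document}
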